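\documentclass[english]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newtheorem{Defi}[theo]{Definition}
\newtheorem{question}[theo]{Question}
\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Calabi--Yau manifolds are approximately elliptically connected}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that every projective manifold with vanishing first Chern class is a Hausdorff limit of elliptic curves of the ambient projective space, and is strongly approximately elliptically connected. This answers a question of Voisin.
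\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

One of the conjectures of Lang \cite{lang} predicts, in its strong form, that a projective manifold which is not of general type is swept out by nonconstant rational images of abelian varieties. The test case is that of \emph{Calabi--Yau manifolds}, by which we mean connected compact K\"ahler manifolds of positive dimension with $c_1=0$ in real cohomology. Two difficulties appear here. For a very general quintic threefold, the prediction conflicts with Clemens' conjecture (see \cite{voisin}). For an arbitrary simply connected projective Calabi--Yau manifold, already for a threefold of Picard number one, no way of producing a single rational or elliptic curve is known.

Voisin proposed in \cite{voisin} to look for these curves near $X$ instead of inside $X$.

\begin{Defi}[Voisin]
A subvariety $X$ of a projective manifold $P$ is approximately elliptically connected in $P$ {\bf in the na\"{\i}ve sense} if each Euclidean neighborhood of $X$ contains a chain of elliptic curves joining any two given points of $X$. It is {\bf strongly} approximately elliptically connected if this holds for all embeddings of $X$ in a product of two projective spaces.
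\end{Defi}

She also introduced a cohomological variant, and asked whether every Calabi--Yau manifold is approximately rationally or elliptically connected in one of these senses \cite[Question 2.7]{voisin}. She treated abelian varieties, as well as some manifolds covered by elliptic curves or abelian surfaces. These arguments start from curves already known to exist on special varieties. We answer the question in general.

\begin{theo}\label{theomain}
Let $X$ be a Calabi--Yau manifold, $P$ a product of projective spaces and $\phi:X\rightarrow P$ a holomorphic map. For any $\varepsilon>0$, there are an elliptic curve $E$ and a holomorphic map $u:E\rightarrow P$ such that the Hausdorff distance between $u(E)$ and $\phi(X)$ is less than $\varepsilon$.
\end{theo}

\begin{coro}\label{corostrong}
Every projective Calabi--Yau manifold $X$ is strongly approximately elliptically connected. If $U$ is a neighborhood of $X\subset\PP^N$, any two points of $X$ lie on one irreducible curve of geometric genus one contained in $U$.
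\end{coro}

When the fundamental group is finite, the curves also satisfy a Runge theorem. We write $\overline\Delta$ for the closed unit disc.

\begin{theo}\label{theorunge}
In Theorem \ref{theomain}, assume that $\pi_1(X)$ is finite and let $d:\overline\Delta\rightarrow X$ be holomorphic. Then one can choose $u$ and a holomorphic embedding $\iota:\overline\Delta\rightarrow E$ so that $u\circ\iota$ is uniformly $\varepsilon$-close to $\phi\circ d$.
\end{theo}

We also get an approximate form of Lang's prediction.

\begin{coro}\label{corolang}
Let $X\subset\PP^N$ be a connected projective manifold whose canonical bundle is semiample and not big. In any neighborhood of $X$, there is an elliptic curve through each point of $X$, and $X$ is approximately elliptically connected in the na\"{\i}ve sense.
\end{coro}

\begin{rema}{\rm
Simple abelian varieties of dimension at least two show that the curves of Theorem \ref{theomain} can in general be taken neither inside $X$ nor rational \cite[Lemma 0.10]{voisin}. By Brody's lemma, the existence of even one elliptic curve in each neighborhood of $X$ implies that $X$ is not Kobayashi hyperbolic \cite[Lemma 0.13]{voisin}. For general Calabi--Yau manifolds, this consequence was obtained only recently, in \cite{openai} (see also \cite{iwai}, \cite{lswz}).}
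\end{rema}

The main step takes place inside the manifold, and does not need projectivity. Let $w=t+i\theta$ be the coordinate on the cylinder $\C/2\pi i\Z$.

\begin{theo}\label{theoannuli}
Let $Y$ be a simply connected compact K\"ahler manifold with a Ricci-flat metric. There is $\delta_*>0$ with the following property. For any holomorphic map $f_0$ from a neighborhood of the circle $\{t=0\}$ to $Y$, there are $L\geq1$ and a holomorphic map $f$ from a neighborhood of $\{0\leq t<L+\delta_*\}$ to $Y$ such that

i) on the circle $\{t=0\}$, $f$ is as close as we wish to $f_0$ in the $C^1$ topology;

ii) $|f'|\leq 1/\delta_*$ on $\{|t-L|<\delta_*\}$.
\end{theo}

Thus any holomorphic annulus, however complicated, can be continued after an arbitrarily small perturbation until its end belongs to a \emph{fixed} compact family. We alternate this operation with excursions to prescribed points of $Y$. By compactness, two of the successive ends almost coincide. The part between them is a torus which is holomorphic up to small jumps, and we remove the jumps using the automorphisms of $P$.

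Theorem \ref{theoannuli} is proved in section \ref{sec1}, by minimizing a weighted area from which a reward for the modulus of the annulus is subtracted. The second variation along frames which are unitary on the boundary is borrowed from the work on extremal discs in \cite{openai}, \cite{iwai}, \cite{lswz}. Such frames go back to Wiener and Masani \cite{wm} (see also \cite{br}). The points specific to this paper are the use of annuli, which makes the bound in ii) independent of $f_0$, and a correction to the area which exploits the holonomy of $Y$. The elliptic curves are constructed in section \ref{sec2}. We do not obtain Voisin's cohomological variant (see Remark \ref{remacoh}).

\section{Continuation of holomorphic annuli}\label{sec1}

This section is devoted to the proof of Theorem \ref{theoannuli}. Let $n=\dim Y>0$ and $\Sigma_\ell=\{0\leq t\leq\ell\}$. We write $a\lesssim b$ if $a\leq Cb$, where $C$ depends only on $Y$. Norms are normalized so that the area of a holomorphic map $f$ is $\int|f'|^2dt\,d\theta$. Differences of points of $Y$ are taken in a fixed smooth Euclidean embedding.

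For $\xi\in T_Y$, let $K(\xi)$ be the curvature endomorphism in the direction $(\xi,\overline\xi)$, so that holomorphic sections $v$ of $f^*T_Y$ satisfy
\begin{equation}\label{eqK}
\nabla_{\overline w}\nabla_wv=-K(f')v .
\end{equation}
It is Hermitian, $|K(\xi)|\lesssim|\xi|^2$, and $\tr K(\xi)=0$ since the metric is Ricci-flat. For nonzero holomorphic sections of $f^*T_Y$ or of its dual, we have $\Delta\log|v|^2\geq-C|f'|^2$. We will use two standard facts.

(a) There is $\varepsilon_0>0$ such that a holomorphic map of area $a\leq\varepsilon_0$ on a disc of radius $r$ satisfies $|f'|^2\lesssim a/r^2$ at the center. A sequence of holomorphic maps of bounded area has a subsequence converging, locally uniformly outside a finite set, to a map which is holomorphic everywhere \cite[Chapter 4]{ms}.

(b) If $|f'|\leq1$ on a disc of radius $r\leq1$, the covariant derivatives of order $j\leq2$ of a holomorphic section $v$ of $f^*T_Y$ at the center are bounded by $Cr^{-j}$ times the quadratic mean of $|v|$ on the disc. This is Cauchy's estimate in a chart.

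\subsection{The variational problem}

For a function $\rho$ on the total space of $T_Y$, let $\square\rho$ be the trace of its complex Hessian on the horizontal subspaces of the Levi-Civita connection. Simple connectedness is used only in the following lemma.

\begin{lemm}\label{lerho}
There are $c>0$ and a smooth real function $\rho$ on $T_Y$, polynomial of bidegree $(2,2)$ on each fiber, such that $\square\rho(\xi)\leq|K(\xi)|^2-c|\xi|^4$.
\end{lemm}
{\bf Proof.} Functions of this kind are the sections of a tensor bundle on $Y$. In normal holomorphic coordinates one sees that $\square$ differs from $\sum\nabla_a\nabla_{\overline a}$ and from $\sum\nabla_{\overline a}\nabla_a$ by contractions with the Ricci tensor. Hence $\square$ is a negative multiple of $\nabla^*\nabla$. By elliptic theory, the section $q=|K|^2=\tr K^2$ can be written $q=q_0+\square\rho$, where $q_0$ is its orthogonal projection on the parallel sections. The number $q_0(\xi)$ is the mean of $q$ over all parallel translates of $\xi$, for the volume of $Y$ and the Haar measure of the holonomy group.

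By \cite{beauville}, $Y$ is a Riemannian product of non-flat manifolds $Y_j$ with holonomy $SU$ or $Sp$. These groups are transitive on spheres. If $q_0(\xi)=0$ and $\xi$ has a nonzero component along $Y_j$, then $K$ vanishes identically on $T_{Y_j}$, which is absurd. So $q_0(\xi)\geq c|\xi|^4$.
\cqfd

We multiply $\rho$ by a smooth compactly supported function of $|\xi|^2$, equal to $1$ for $|\xi|\leq2$, and keep the same name. For $s\geq0$ put
$$p(s)=3-\tfrac12(2-s)_+^2,\qquad\chi(s)=\big((s-1)(2-s)\big)_+^4,$$
$$F(s,\xi)=p(s)|\xi|^2+\eta\,\chi(s)\rho(\xi).$$
Three small positive constants $\eta,\,c_0,\,\delta_*$, depending only on $Y$, will be chosen in this order. The implied constants which serve to choose one of them do not depend on it, nor on the following ones. To begin with, $\eta$ is so small that $\frac12|\xi|^2\leq F\leq4|\xi|^2$.

Choose $\ell_0>0$ such that $f_0$ is holomorphic near $\Sigma_{3\ell_0}$. Let $T$ be a large parameter. All statements below hold for $T$ large enough, and $P(T)$ denotes any quantity which is then bounded by a fixed power of $T$. Put
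$$k=2n+5,\qquad Q=T^{2k},\qquad\kappa=Q^{-5},\qquad\mu=Q^{100}.$$
To $\ell\in[\ell_0,T]$ we attach
$$\tau=\frac T\ell\geq1,\qquad\delta=\delta_*\tau^{-k},\qquad\Lambda=\frac{c_0}{\tau\delta^2},\qquad s=\frac{\ell-t}\delta,\qquad d\nu=\frac{dt\,d\theta}{\delta^2}.$$
Note that $\tau^2\delta\leq\delta_*$ and $\delta/\ell\leq\delta_*/T$. The part $\{s\leq3\}$ of $\Sigma_\ell$ will be called the \emph{layer}. For a holomorphic map $f$ of finite area from the interior of $\Sigma_\ell$ to $Y$, we write $\xi=\delta f'$ and
$$\E(\ell,f)=\int_{\Sigma_\ell}F(s,\xi)\,d\nu+\mu\int_{\kappa\leq t\leq2\kappa}|f-f_0|^2dt\,d\theta .$$
The last term will be called the \emph{penalty}.

\begin{lemm}\label{lemin}
The function $\E(\ell,f)-\int_{3\ell_0}^\ell\Lambda$ attains its minimum. At a minimum, $\ell\geq2\ell_0$, and both the area of $f$ and the penalty are at most $Q$.
\end{lemm}
{\bf Proof.} A minimizing sequence has bounded area, so existence follows from (a) and Fatou's lemma. The competitor $(3\ell_0,f_0)$ gives $0\leq\E(\ell,f)\leq C_0+\int_{3\ell_0}^\ell\Lambda$, with $C_0$ independent of $T$. Now $\int_{2\ell_0}^{3\ell_0}\Lambda$ tends to infinity with $T$, while $\int_{3\ell_0}^T\Lambda=O(T^{2k-1})$.
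\cqfd

We fix a minimum $(\ell,f)$. Our aim is to show that $\ell=T$.

\begin{lemm}\label{lelip}
On the layer, $|\xi|\leq1$. Near $\{t=0\}$, $|f'|\leq P(T)$. In particular $f$ is Lipschitz on $\Sigma_\ell$.
\end{lemm}
{\bf Proof.} We compare $f$ with its restriction to a smaller annulus. Let $w_0$ be a point of $\{t=\ell\}$, and let $0<r\leq C_1\delta$, with an absolute constant $C_1$ specified below. Put $j=\lceil\tau\rceil$, so that $jr\leq1$ for small $\delta_*$, and
$$z=e^{w-w_0-r},\qquad g=\frac{z^j}{1-z},\qquad b=\max_{t=0}|g|\leq1 .$$
On $\Sigma_\ell$ we have $|g|\lesssim1/r$ and $|g'|\lesssim1/r^2$. Let $\epsilon=c_1r^2$, $\tilde\ell=\ell-3j\epsilon$ and $\psi(w)=w+\epsilon(b-g(w))$. For a small absolute constant $c_1$ we have $|\psi(w)-w|\leq r/2$ and $|\psi'-1|\leq1/4$, so $\psi$ is injective. Since $g=\frac1{1-z}-\sum_{m<j}z^m$, the harmonic function
$$D=(\ell-\re\psi)-(\tilde\ell-t)=3j\epsilon-\epsilon b+\epsilon\re g$$
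satisfies
$$D\geq j\epsilon+\epsilon\re\frac1{1-z}\geq j\epsilon .$$
As $\re\psi\geq0$ on $\{t=0\}$, it follows that $\psi$ maps $\Sigma_{\tilde\ell}$ into $\Sigma_\ell$. For $|w-w_0|\leq r$ we have $\re\frac1{1-z}\gtrsim1/r$. Hence the image misses the half-disc of center $w_0$ and radius $c_2r$, for an absolute $c_2>0$. We take $C_1=6/c_2$.

Let $\tilde\delta$ be attached to $\tilde\ell$, so that $0\leq1-\tilde\delta/\delta\leq3kj\epsilon/\ell\leq D/(4\delta)$. For $w\in\Sigma_{\tilde\ell}$ put
$$\tilde s=(\tilde\ell-t)/\tilde\delta,\qquad s=(\ell-\re\psi(w))/\delta=(\tilde s\tilde\delta+D)/\delta,\qquad\lambda=\tilde\delta\psi'(w)/\delta .$$
We claim that, for small $\eta$ and all $\xi$,
\begin{equation}\label{eqmono}
|\lambda|^{-2}F(\tilde s,\lambda\xi)\leq F(s,\xi).
\end{equation}
If $\tilde s\geq2$, then $s\geq2$ and both sides equal $3|\xi|^2$. If $\tilde s\leq2$, then $s-\tilde s\geq D/(2\delta)$. If moreover $\tilde s\geq1$, Harnack's inequality gives $|\psi'-1|=|\nabla D|\lesssim D/\delta$, hence $|\lambda-1|\lesssim\min(1,s-\tilde s)$. The formulas for $p$ and $\chi$ give
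$$|\chi(s)-\chi(\tilde s)|+\chi(\tilde s)\min(1,s-\tilde s)\lesssim p(s)-p(\tilde s).$$
As $|\rho(\xi)|\lesssim|\xi|^2$ and $\big||\lambda|^{-2}\rho(\lambda\xi)-\rho(\xi)\big|\lesssim|\lambda-1||\xi|^2$, this proves (\ref{eqmono}).

By (\ref{eqmono}) and a change of variables, passing from $(\ell,f)$ to $(\tilde\ell,f\circ\psi)$ lowers the first integral in $\E$ by at least half the area of $f$ on the omitted half-disc. On $\{t\leq\ell/2\}$, the map $\psi$ is $\epsilon P(T)e^{-T/2}$-close to the identity in the $C^1$ norm. The same change of variables then shows that the penalty changes by less than $\epsilon$. The reward $\int\Lambda$ drops by $O(\Lambda\tau\epsilon)$, and $\Lambda\tau\geq1$ for small $\delta_*$. By minimality, the area of $f$ on the half-disc is
$$\lesssim\Lambda\tau r^2=c_0r^2/\delta^2 .$$
The disc of radius $x$ around a point at distance $x\leq3\delta$ from $\{t=\ell\}$ lies in a half-disc of radius $2x$. For small $c_0$, (a) therefore gives $\delta|f'|\leq1$ at this point.

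For $w_0$ on $\{t=0\}$ and $r\leq\kappa$, take instead $z=e^{w_0-w-r}$, $\psi(w)=w+\epsilon/(1-z)$ and $\tilde\ell=\ell-\epsilon/(1-e^{-\ell_0})$. Again $\psi$ embeds $\Sigma_{\tilde\ell}$ in $\Sigma_\ell$ and misses a half-disc of radius $c_2r$. Outside the layer, the first integral is three times the area. On $\{t\geq\kappa/2\}$, $\psi$ is $\epsilon P(T)$-close to the identity in the $C^1$ norm, so all the other changes are at most $\epsilon P(T)$. The area of $f$ on the half-disc is thus at most $P(T)r^2$, and we conclude by (a).
\cqfd

\subsection{The second variation}

We need variations of $f$ which are orthogonal at the end of the annulus and negligible at its beginning.

\begin{lemm}\label{leframe}
There are holomorphic sections $v_1,\ldots,v_n$ of $f^*T_Y$, of class $W^{1,4}$ on $\Sigma_\ell$, with the following properties, where $a=|v_1\wedge\cdots\wedge v_n|^{2/n}$.

i) On the layer, $\frac12\leq a\leq2$, and $\log a$ is harmonic with gradient $O(\tau)$. On $\{t=\ell\}$, the $v_m$ are orthogonal and $|v_m|^2=a$.

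ii) The following three quantities are at most $P(T)e^{-T}$:
$$\int_{\kappa\leq t\leq2\kappa}|v_m|^2dt\,d\theta,\qquad\max_{t=0}|v_m|^2,\qquad-\frac d{dt}\Big|_{t=0}\int|v_m|^2d\theta .$$
\end{lemm}
The last derivative exists: by (\ref{eqK}), the second derivative of $\int|v_m|^2d\theta$ is integrable on $[0,\ell]$.

\medskip
{\bf Proof.} Extend $f$ to a Lipschitz map on a larger open annulus. The operator $\nabla_{\overline w}$ has bounded coefficients, so its kernel contains local frames of class $W^{1,4}$. It defines a holomorphic bundle, which is trivial since the annulus is open. Let $H$ be the Gram matrix of a global holomorphic frame.

The universal cover of $\Sigma_\ell$ is a strip, on which $H^{\pm1}$ are bounded. By the theorem of Wiener and Masani \cite{wm}, there is a holomorphic matrix $\Psi$ on the strip, bounded with bounded inverse, such that $\Psi^*H\Psi=I$ almost everywhere on the boundary. It is unique up to a constant unitary factor on the right. Extend $\Psi$ across a boundary line by giving it the value $H(w)^{-1}(\Psi(w)^*)^{-1}$ at the mirror image of $w$. The boundary values match, and the $\overline\partial$ of the extension is $O(|\nabla H|)\in L^4$. So $\Psi$ is locally $W^{1,4}$ up to the boundary.

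We obtain a holomorphic frame $e_1,\ldots,e_n$ on the strip, orthonormal on the boundary. By uniqueness, its monodromy is a constant unitary matrix, which we diagonalize:
$$e_m(w+2\pi i)=e^{-2\pi i\sigma_m}e_m(w),\qquad0\leq\sigma_m<1 .$$
The function $\log|e_1\wedge\cdots\wedge e_n|$ is harmonic by Ricci-flatness and vanishes on the boundary, so it is zero. Let $G$ be the positive Green function of the half-cylinder $\{t>0\}$ and let $U(w)=C\int_{\Sigma_\ell}G(w,\cdot)|f'|^2$. For suitable $C$, the maximum principle applied to the frame and to its dual gives
$$e^{-U}\leq|e_m|^2\leq e^{U}.$$

If the area of $f$ concentrates near $\{t=0\}$, then $U$ can be large on the support of the penalty. We compensate by a scalar factor. The explicit formula for $G$ gives $G(w,w')\lesssim t/\min(1,t')$ for $t\leq1$, $t'\geq2t$. Put $\sigma=\kappa^{1/2}$, $\sigma'=\kappa^{1/4}$, and for $t>-\sigma$ let
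$$U_1(w)=C\int_{0\leq t'\leq\sigma}G(w+\sigma,w'+\sigma)|f'(w')|^2 .$$
This function is superharmonic and nonnegative. Since the area is at most $Q=\kappa^{-1/5}$, we have $U\leq U_1+1$ for $t\leq2\kappa$, and $U_1\leq1$ for $t\geq\sigma'$. Let $\vartheta_0(t)$ pass from $0$ to $1$ on $[\sigma',2\sigma']$, with derivative $O(1/\sigma')$. We apply H\"ormander's $L^2$ estimate \cite{hormander} on $\{-\sigma<t<\ell+1\}$ with the subharmonic weight $(2-t/\sigma')_+^2-U_1$. Its first term is bounded, and has Laplacian $2/\sigma'^2$ where $\vartheta_0'\neq0$. We get a function $g$ with
$$\overline\partial g=\overline\partial\vartheta_0,\qquad\int|g|^2e^{U_1}\lesssim\sigma' .$$
The function $h=\vartheta_0-g$ is holomorphic. By Cauchy's estimates, $|h-1|+|h'|$ tends to $0$ uniformly on the layer as $T\rightarrow\infty$, and $|h|+|h'|\leq P(T)$ near $\{t=0\}$. Moreover $\int_{\kappa\leq t\leq2\kappa}|h|^2e^U\lesssim1$. With $j=\lceil\tau\rceil$, the sections
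$$v_m=h\,e^{(j+\sigma_m)(w-\ell)}e_m$$
are single valued. They satisfy i) because $\tau\delta\leq\delta_*$, and the first two bounds of ii) because $\tau\ell=T$. For the third bound, use $|e_m|^2\geq1-U$, with equality at $t=0$, and $\int U\,d\theta\lesssim Qt$.
\cqfd

On the layer put $y=a^{-1}\sum|v_m|^2-n$. By Hadamard's inequality $y\geq0$, and $y=0$ on $\{t=\ell\}$.

\begin{lemm}\label{lelevi}
We have $\displaystyle\int_{s\leq2}y\,d\nu+\int\chi|\xi|^4d\nu\lesssim\tau$.
\end{lemm}
The layer has $\nu$-measure $6\pi/\delta$, which is much larger than $\tau$. So the lemma says that $\xi$ is small on most of the support of $\chi$.

\medskip
{\bf Proof.} Call the two integrals $I_1$ and $I_2$. By \cite[Theorem 1.1]{forstneric}, the holomorphic maps $\Sigma_\ell\rightarrow Y$ of class $W^{1,4}$ form a complex Banach manifold, whose tangent space at $f$ consists of the holomorphic $W^{1,4}$ sections of $f^*T_Y$. So each $v_m$ is the derivative at $x=0$ of a holomorphic family $f_x$. By minimality, the sum over these $n$ families of $\partial_x\partial_{\overline x}\E(\ell,f_x)$ at $x=0$ is nonnegative. The penalty contributes at most $P(T)e^{-T}\leq1$ to this sum. We estimate the two other contributions.

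\smallskip
\emph{The weighted area.} As the K\"ahler form is closed, $\partial_x\partial_{\overline x}|f_x'|^2=\partial_w\partial_{\overline w}|v_m|^2$. With $M(t)=\sum_m\int|v_m|^2d\theta$, the contribution is therefore one quarter of
$$\int_0^\ell p(s)M''dt=M'(\ell)-3M'(0)+\delta^{-1}\int_{s\leq2}p'(s)M'dt .$$
On the layer write $M=M_0+M_1$, with $M_0=n\int a\,d\theta$ and $M_1=\int ay\,d\theta$. Then $|M_0'|\lesssim\tau$. Since $M_1\geq0=M_1(\ell)$, we have $M_1'(\ell)\leq0$. Integrating by parts again, $\delta^{-1}\int p'M_1'dt=-\int_{s\leq2}ay\,d\nu$. Using Lemma \ref{leframe}, ii) for $M'(0)$, we bound the contribution by
\begin{equation}\label{eqarea}
C\tau-\tfrac18I_1 .
\end{equation}

\emph{The term in $\rho$.} Write $\nabla=\delta\nabla_w$, $\overline\nabla=\delta\nabla_{\overline w}$ and $K=K(\xi)$. Locally on the layer $a=|h_0|^2$, with $h_0$ holomorphic. Put $u_m=v_m/h_0$ and
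$$\Gamma=\sum u_m\otimes u_m^*,\qquad N=\sum\nabla u_m\otimes(\nabla u_m)^* .$$
These semipositive endomorphisms do not depend on the choice of $h_0$. We have $\det\Gamma=1$ and $\tr\Gamma=n+y$. So $y$ is the sum of the numbers $\lambda-1-\log\lambda$ over the eigenvalues $\lambda$ of $\Gamma$, which gives $|\Gamma-I|\lesssim y+\sqrt y$. As $|\xi|\leq1$, for every $\beta>0$ we get
\begin{equation}\label{eqyoung}
|\xi|^4|\Gamma-I|\leq\beta|\xi|^4+C_\beta y .
\end{equation}

The holomorphic curve $x\mapsto\delta f_x'(w)$ in $T_Y$ has horizontal velocity $v_m$ and vertical velocity $\nabla v_m$. The horizontal, mixed and vertical blocks of the complex Hessian of $\rho$ are $O(|\xi|^4)$, $O(|\xi|^3)$ and $O(|\xi|^2)$. Summed over $m$, the horizontal block gives $a\,\square\rho+O(|\xi|^4|\Gamma-I|)$. For the other two blocks we use
$$|\xi|^3|v_m||\nabla v_m|\leq\beta|\xi|^4|v_m|^2+\beta^{-1}|\xi|^2|\nabla v_m|^2,\qquad\sum|\nabla v_m|^2\lesssim\tr N+\tau^2\delta^2(n+y).$$
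Take $\beta$ small. By Lemma \ref{lerho} and (\ref{eqyoung}), the contribution is at most
\begin{equation}\label{eqrho}
\eta\int\chi\,\big(-c'|\xi|^4+C|K|^2+C|\xi|^2\tr N+Cy+C\tau^2\delta^2\big)d\nu ,
\end{equation}
where $c'>0$ depends only on $Y$. The last term integrates to $O(\tau^2\delta)=O(1)$.

It remains to control $K$ and $N$ by $y$. From (\ref{eqK}) we get $\overline\nabla\nabla\Gamma=N-K\Gamma$. Since $\tr K=0$, this yields
\begin{equation}\label{eqbochner}
K=N-K(\Gamma-I)-\overline\nabla\nabla(\Gamma-I),\qquad\tr N=\overline\nabla\nabla y+\tr\big(K(\Gamma-I)\big).
\end{equation}
Multiply the second identity by $\chi|\xi|^2$ and integrate by parts. By (b), $\nabla\overline\nabla(\chi|\xi|^2)$ is bounded, so that
\begin{equation}\label{eqN}
\int\chi|\xi|^2\tr N\,d\nu\lesssim\beta I_2+C_\beta I_1 .
\end{equation}
Next let $R=|\nabla\overline\nabla(\chi K)|$. Consider a point where $d=\min(s-1,2-s)$ is positive. As $\chi$ vanishes to order four at $1$ and $2$, (b) bounds $R^2$ at this point by $Cd^4$ times the mean of $|\xi|^4$ on the disc of radius $\delta d/2$. On this disc $\chi$ is comparable to $d^4$. Hence $R\lesssim1$ and, by Fubini, $\int R^2d\nu\lesssim I_2$. It follows that $\int R\,|\Gamma-I|\,d\nu\lesssim\beta I_2+C_\beta I_1$. Pairing the first identity of (\ref{eqbochner}) with $\chi K$, and using (\ref{eqyoung}) and (\ref{eqN}), we obtain
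$$\int\chi|K|^2d\nu\lesssim\beta I_2+C_\beta I_1 .$$
For small $\beta$, (\ref{eqrho}) is thus at most $\eta(-\frac{c'}2I_2+CI_1+C)$. We finally fix $\eta$ so that $C\eta\leq1/16$, and add (\ref{eqarea}).
\cqfd

\subsection{Varying the modulus}

\begin{lemm}\label{lemodulus}
If $\delta_*$ is small enough, then $\ell=T$.
\end{lemm}
{\bf Proof.} Assume $\ell<T$. We show that the annulus can be lengthened at a cost smaller than the reward $\Lambda$.

Let $\vartheta(t)$ be equal to $0$ for $s\geq1.6$ and to $1$ for $s\leq1.4$, with $|\vartheta'|\lesssim1/\delta$. For small real $x$, identify $\Sigma_\ell$ with $\Sigma_{\ell+x}$ by $t\mapsto t+x\vartheta(t)$. Holomorphic maps $f_x$ on $\Sigma_{\ell+x}$ then become solutions $u$ on $\Sigma_\ell$ of
$$(1+x\vartheta')^{-1}\partial_tu+i\partial_\theta u=0,$$
and $f_x'$ becomes $-i\partial_\theta u$. The linearized equation at $(0,f)$ is
\begin{equation}\label{eqlin}
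2\nabla_{\overline w}W=\vartheta'f' .
\end{equation}
The operator $\nabla_{\overline w}:W^{1,4}\rightarrow L^4$ has a right inverse, given by the Cauchy transform in a holomorphic frame. By the implicit function theorem, any $W^{1,4}$ solution $W$ of (\ref{eqlin}) is the derivative of a family of solutions. Since $\ell_0<\ell<T$, this family satisfies
\begin{equation}\label{eqEL}
\frac d{dx}\Big|_{x=0}\E(\ell+x,f_x)=\Lambda .
\end{equation}

We now construct a small solution of (\ref{eqlin}). On the layer, $\delta^2\Delta\log|v_m|^2\geq-C$. Lemma \ref{lelevi} and the mean value inequality give
$$|v_m|\lesssim\frac{\tau^{1/2}}{2-s},\qquad\delta|\nabla_\theta v_m|\lesssim\frac{\tau^{1/2}}{(2-s)^2}\qquad(1\leq s<2).$$
The first bound extends to $0\leq s\leq1$ by the maximum principle. Let $\|\cdot\|_s$ be the $L^2(d\theta)$ norm on the circle of given $s$. By (b) and Lemma \ref{lelevi}, $\int|\xi|^4d\theta\lesssim\tau\delta$ for $1.3\leq s\leq1.7$. Write $f'=\sum c_mv_m=c\cdot v$ on the layer, and put
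$$\Theta=\tau^{n/2}(\tau\delta)^{1/4}.$$
By Cramer's rule, $\|c\|_s\lesssim\tau^{-1/2}\Theta/\delta$ for $1.3\leq s\leq1.7$.

Split the Laurent series of $c$ in $e^w$ as $c_++c_-$, according to nonnegative and negative exponents. Then $c_+$ is holomorphic for all $t<\ell$, and $c_-$ extends across $\{t=\ell\}$. The bound just obtained for $c$ holds for $c_+$ and $\delta c_+'$ when $s\geq1.4$, and for $c_-$ and $\delta c_-'$ when $s\leq1.6$. The section
$$W=\vartheta\,c_-\cdot v-(1-\vartheta)\,c_+\cdot v$$
is of class $W^{1,4}$, solves (\ref{eqlin}), and satisfies
\begin{equation}\label{eqW}
\|W\|_s\lesssim\frac{\Theta}{\delta(2-s)}\quad(0\leq s<2),\qquad\delta\|\nabla_\theta W\|_s\lesssim\frac\Theta{\delta(2-s)^2}\quad(1\leq s<2).
\end{equation}

Let $\delta_x$ be attached to $\ell+x$. The first integral in $\E(\ell+x,f_x)$ is
$$\int_{\Sigma_\ell}F\Big(\frac{\ell-t+x(1-\vartheta)}{\delta_x},\,-i\delta_x\partial_\theta u\Big)\frac{1+x\vartheta'}{\delta_x^2}\,dt\,d\theta .$$
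So the left hand side of (\ref{eqEL}) is the sum of the following terms.

\smallskip
1) The variation of $\delta_x$ only affects $\{s\leq2\}$. Its logarithmic derivative is $k/\ell\leq k\tau$, so it contributes $O(\tau/\delta)$.

2) The explicit occurrences of $x\vartheta'$ and $x(1-\vartheta)$ contribute
$$O\Big(\delta^{-1}\int_{1.4\leq s\leq2}(2-s)|\xi|^2d\nu\Big)=O\Big(\delta^{-1}\int\chi^{1/4}|\xi|\,d\nu\Big)=O(\Theta/\delta^2),$$
by H\"older's inequality and Lemma \ref{lelevi}.

3) The variation of $u$ in $\eta\chi\rho$ contributes $O\big(\int\chi(|W|+\delta|\nabla_\theta W|)d\nu\big)$, which is $O(\Theta/\delta^2)$ by (\ref{eqW}).

4) As $-i\nabla_\theta=\nabla_w-\nabla_{\overline w}$, the variation of $u$ in the weighted area contributes
$$\int p(s)\big(\partial_t\re\langle W,f'\rangle-\vartheta'|f'|^2\big)dt\,d\theta .$$
The part containing $\vartheta'$ is bounded as in 2). Integrate the other part by parts in $t$. The term on $\{t=\ell\}$ and the term containing $p'=(2-s)_+$ are $O(\Theta/\delta^2)$ by (\ref{eqW}). The term on $\{t=0\}$ is at most $P(T)e^{-T/2}$ by Lemmas \ref{lelip} and \ref{leframe}.

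5) The penalty contributes at most $P(T)e^{-T/2}$ by Lemma \ref{leframe}.

\smallskip
Multiplying (\ref{eqEL}) by $\tau\delta^2$, and recalling that $k=2n+5$, we find
$$c_0\lesssim\tau\Theta+\tau^2\delta\leq\delta_*^{1/4}+\delta_* .$$
This is false for small $\delta_*$, whose choice depends only on $Y$.
\cqfd

{\bf Proof of Theorem \ref{theoannuli}.} We now have $\ell=T$ and $\delta=\delta_*$. By Lemma \ref{lelip}, $|f'|\leq1/\delta_*$ for $T-3\delta_*\leq t<T$.

Divide $\{\kappa\leq t\leq2\kappa\}$ into $\lceil Q/\varepsilon_0\rceil$ annuli of equal width $r$, which is comparable to $Q^{-6}$. On one of them, the area of $f$ is at most $\varepsilon_0$. Use the coordinate $w/r$ on the middle half of this annulus. There $f-f_0$ is bounded in $C^2$ by (a) and (b), and its $L^2$ norm is at most $r^{-1}(Q/\mu)^{1/2}=O(Q^{-43})$. By interpolation, its $C^1$ norm on the middle circle $\{t=t_1\}$ is $O(Q^{-43/3})$. In the coordinate $w$, this norm is thus $O(Q^{-8})$. Since also $t_1\rightarrow0$ as $T\rightarrow\infty$, the map $f(w+t_1)$ and the number $L=T-\delta_*-t_1$ have the required properties.
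\cqfd

\section{Construction of elliptic curves and further questions}\label{sec2}

\subsection{Removing small jumps}

Let $\|\cdot\|_{\mathcal W}$ be the Wiener norm of a matrix valued function on the circle, that is, the sum of the operator norms of its Fourier coefficients. It is submultiplicative, and is dominated by a multiple of the $C^1$ norm. For a loop $u$ in $\PP^N$, let $\Pi_u(\theta)$ be the orthogonal projector with kernel the line $u(\theta)$. The mean of $\Pi_u$ is invertible exactly when $u$ is nonconstant. We say that $u$ is \emph{$B$-spread} if $\|\Pi_u\|_{\mathcal W}\leq B$ and this mean has an inverse of norm at most $B$.

For two loops $u^-,u^+$, put
$$J(u^-,u^+)=(\Pi_{u^-}-\Pi_{u^+})(I-\Pi_{u^-}).$$
The matrix $I+J$ maps the line $u^-(\theta)$ into the line $u^+(\theta)$. We call $\|J\|_{\mathcal W}$ the \emph{gap} between the two loops. It tends to zero when they converge in $C^1$ to the same loop.

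The point of the next lemma is that its constant depends neither on the length of the torus nor on the degree of the map.

\begin{lemm}\label{leglue}
Given $B\geq1$ and $\varepsilon>0$, there is $\beta>0$ with the following property. Let $E=\C/(2\pi i\Z+L\Z)$ with $L\geq1$. Let $u$ be a holomorphic map to $\PP^N$, defined outside finitely many circles $\{t=t_m\}$, $m\geq1$, of $E$, with $C^1$ boundary values $u_m^-$ on the left and $u_m^+$ on the right. Assume that the sum of the gaps is at most $\beta$, and that $u$ is $B$-spread on some other circle $\{t=t_0\}$. Then $u$ is uniformly $\varepsilon$-close to a holomorphic map $E\rightarrow\PP^N$.
\end{lemm}
{\bf Proof.} Put $J_m=J(u_m^-,u_m^+)$ for $m\geq1$. Put $J_0=M\Pi$, where $\Pi$ is the projector of $u$ on $\{t=t_0\}$ and $M$ is a constant matrix to be determined. Note that $I+J_0$ fixes the line $u$ along this circle. We look for a small matrix function $G$, holomorphic outside the circles, such that
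\begin{equation}\label{eqRH}
G_m^--G_m^+=(I+G_m^+)J_m\qquad(m\geq0).
\end{equation}
Then $(I+G)u$ is continuous on $E$, hence holomorphic.

Consider first the linear problem $G_m^--G_m^+=D_m$. A Fourier term $Ce^{ik\theta}$ of $D_m$, with $k\neq0$, is the jump of the function equal to
$$\frac{Ce^{k(w-t_m)}}{1-e^{-kL}}\qquad\text{for }t_m-L<t<t_m .$$
The constant terms are the jumps of a locally constant function, provided that their sum is zero. Under this condition we obtain a solution, linear in $(D_m)$, whose Wiener norm on every circle is at most $2\sum\|D_m\|_{\mathcal W}$.

Now let $(G_m^+)$ be given, with $\max\|G_m^+\|_{\mathcal W}\leq1/(4B^2)$. The linear map sending $M$ to the mean of $(I+G_0^+)M\Pi$ has an inverse of norm at most $2B$. So there is a unique $M$ for which the means of the right hand sides of (\ref{eqRH}) add up to zero. Its norm and its Lipschitz constant with respect to $(G_m^+)$ are at most $C_B\beta$. Solving the linear problem with these right hand sides defines, for small $\beta$, a contraction. Its fixed point solves (\ref{eqRH}), with $|G|\leq C_B'\beta$.
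\cqfd

\subsection{Two other ways of continuing an annulus}

Let $X$ and $\phi$ be as in Theorem \ref{theomain}. By the theorems of Yau and Beauville--Bogomolov \cite{yau}, \cite{beauville}, $X$ has a finite \'etale cover $A\times Y$, where $A$ is a complex torus and $Y$ is simply connected and Ricci-flat. Either factor may be a point. Theorem \ref{theoannuli} is trivial when $Y$ is a point. We replace $X$ by $A\times Y$. We write $\phi=(\phi_1,\ldots,\phi_r)$, after discarding the factors of $P$ on which $\phi$ is constant.

Let $\lambda$ be a vector of the lattice of $A$, and define
$$\alpha:\C/2\pi i\Z\rightarrow A,\qquad\alpha(w)=\frac{w}{2\pi i}\,\lambda .$$
The circles of constant $t$ are sent to translates of one closed geodesic. By the choice of $\lambda$, we can make these as dense as we wish in $A$. In particular, we may assume that every $\phi_l$ which factors through $A$ is nonconstant on each translate.

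Let $\mathcal K$ be the set of holomorphic maps $\gamma:\{|t|<\delta_*\}\rightarrow Y$ with $|\gamma'|\leq1/\delta_*$. It is compact for locally uniform convergence.

\begin{lemm}\label{lespread}
Let $b=\delta_*/2$. There is $B$ such that, for all $a\in A$ and $\gamma\in\mathcal K$, one can find a holomorphic map $h$ from a neighborhood of $\Sigma_b$ to $Y$, arbitrarily $C^1$-close to $\gamma$ on $\{t=0\}$, for which all the maps $\phi_l(a+\alpha,h)$ are $B$-spread on $\{t=b\}$.
\end{lemm}
{\bf Proof.} By compactness, it suffices to work near a given pair $(a_0,\gamma_0)$. The graph of $\gamma_0$ over $\{|t|\leq3\delta_*/4\}$ has a holomorphic tubular neighborhood \cite[Theorem 1.2]{forstneric}, and its normal bundle is trivial. So there is a holomorphic family of charts $\Psi(w,\cdot)$ of $Y$, defined on a fixed ball of $\C^n$, with $\Psi(w,0)=\gamma_0(w)$. For $\gamma$ near $\gamma_0$, write $\gamma(w)=\Psi(w,x_\gamma(w))$ and put
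$$h(w)=\Psi\big(w,\,x_\gamma(w)+c\,e^{k(w-b)}\big),$$
where $c\in\C^n$ is small and $k$ is a large integer. Then $h\rightarrow\gamma$ near $\{t=0\}$ as $k\rightarrow\infty$. On $\{t=b\}$ our loops are $\theta\mapsto\Phi_l(\theta,k\theta)$, where
$$\Phi_l(\theta,\theta')=\phi_l\big(a+\alpha(w),\,\Psi(w,x_\gamma(w)+ce^{i\theta'})\big),\qquad w=b+i\theta .$$

For cohomological reasons, $\phi_l$ is either nonconstant on every fiber $\{a\}\times Y$, or factors through $A$. In both cases, $\Phi_l$ is nonconstant for $(a,\gamma)=(a_0,\gamma_0)$ and general $c$. Fix such a $c$. For nearby $(a,\gamma)$, the projectors attached to $\Phi_l$ are bounded in $C^3$ on the two-dimensional torus, and their means have bounded inverses. Their double Fourier series converge absolutely and uniformly in $(a,\gamma)$. Hence the restrictions to $\theta'=k\theta$ have bounded Wiener norm, and their means tend to the means over the torus as $k\rightarrow\infty$.
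\cqfd

\begin{lemm}\label{ledisc}
Let $\gamma$ be a holomorphic map to $Y$ defined near $\{t=0\}$, let $d:\overline\Delta\rightarrow Y$ be holomorphic, and let $\theta_0\in\mathbb R$, $\varepsilon>0$. There are $b>0$, a holomorphic map $h$ from a neighborhood of $\Sigma_b$ to $Y$, and a holomorphic embedding $\iota$ of $\overline\Delta$ in the interior of $\Sigma_b$, such that

i) $h$ is $\varepsilon$-close to $\gamma$ in $C^1$ on $\{t=0\}$;

ii) $h\circ\iota$ is $\varepsilon$-close to $d$, and $\iota(\overline\Delta)$ lies within distance $\varepsilon$ of $i\theta_0$.
\end{lemm}
{\bf Proof.} Use the coordinate $z=e^w$, and take $R>1$ close to $1$. Attach to the annulus $\{1/R\leq|z|\leq R\}$ an outward radial segment at $z_0=Re^{i\theta_0}$, and a closed disc $D$ at the end of this segment. Map the resulting compact set to $Y$ by $\gamma$ on the annulus, by $d$ on $D\cong\overline\Delta$, and by a connecting path on the segment. Its complement has two components. By Mergelyan's theorem for maps to manifolds \cite{mergelyan}, this map is a uniform limit of maps $g$ holomorphic in neighborhoods of the compact set. Fix a good approximation $g$.

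Let $\Omega_j$ be the $1/j$-neighborhood of the union of $\{|z|\leq R\}$, the segment and $D$. By Carath\'eodory's kernel theorem \cite{pommerenke}, the normalized Riemann maps $\psi_j:\{|z|<R\}\rightarrow\Omega_j$ converge locally uniformly to the identity. Moreover $\psi_j^{-1}(D)$ shrinks to $z_0$. Indeed, for small $x$ and large $j$, the length-area inequality provides $x'\in(x^2,x)$ such that the crosscut $\Omega_j\cap\{|z-z_0|=x'\}$ through $(R-x')e^{i\theta_0}$ has a preimage of length $O(|\log x|^{-1/2})$. This preimage passes near $z_0$ and separates $\psi_j^{-1}(D)$ from $0$.

It suffices to take $h=g\circ\psi_j$ and $\iota=\psi_j^{-1}|_D$ for large $j$, with $b$ slightly smaller than $\log R$.
\cqfd

\subsection{Proof of the main results}

{\bf Proof of Theorems \ref{theomain} and \ref{theorunge}.} Fix finitely many points $a_j\in A$ and holomorphic discs $d_j:\overline\Delta\rightarrow Y$. We will construct $u:E\rightarrow P$, with image $\varepsilon$-close to $\phi(X)$, together with embeddings $\iota_j:\overline\Delta\rightarrow E$ such that $u\circ\iota_j$ is $\varepsilon$-close to $\phi(a_j,d_j)$. Taking constant discs for which the points $(a_j,d_j)$ are sufficiently dense gives Theorem \ref{theomain}. If the original manifold has finite fundamental group, $A$ is a point, and adding a lift of $d$ to the list gives Theorem \ref{theorunge}.

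Choose $\lambda$ so that the geodesics above are sufficiently dense with respect to $\varepsilon$. Let $B$ be given by Lemma \ref{lespread}. Let $\beta$ be given by Lemma \ref{leglue}, for all the factors of $P$ and with an error much smaller than $\varepsilon$.

We build a piecewise holomorphic map $y:\{t\geq0\}\rightarrow Y$, by translating annuli in the $t$ direction and placing them end to end. The $\nu$-th stage of the construction starts at a time $T_\nu$, and there is $\gamma_\nu\in\mathcal K$ such that the last piece built so far ends with the loop $\gamma_\nu|_{t=0}$. We begin with $T_1=0$ and a constant map $\gamma_1$. Each stage has three steps.

\smallskip
1) Append the annulus given by Lemma \ref{lespread} for $(\alpha(T_\nu),\gamma_\nu)$, stopping slightly after the circle on which the loops are $B$-spread.

2) For each $j$ in turn, choose $\theta_0$ such that $\alpha$ is close to $a_j$ at the corresponding point of the current end circle. Append the annulus given by Lemma \ref{ledisc} for $d_j$ and $\theta_0$.

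3) Append the annulus $\Sigma_L$ given by Theorem \ref{theoannuli}. It ends at a time $T_{\nu+1}\geq T_\nu+1$, and $\gamma_{\nu+1}(w)=f(w+L)$ belongs to $\mathcal K$.

\smallskip
Each piece is holomorphic near its end circle, so the next step applies. At each junction, the loop on the left is known before the loop on the right is chosen. We can thus arrange that, at the $m$-th junction, the two loops are $1/m$-close in $C^1$, and that the gap of each $\phi_l(\alpha,y)$ is at most $2^{-m-1}\beta$.

Since $A\times\mathcal K$ is compact, a subsequence of $(\alpha(T_\nu),\gamma_\nu)$ converges. Take $\nu<\nu'$ large in this subsequence. The loop with which $(\alpha,y)$ leaves $\{t=T_\nu\}$ and the loop with which it reaches $\{t=T_{\nu'}\}$ are then $C^1$-close to one fixed loop. So their images under each $\phi_l$ have a gap at most $\beta/2$. Identifying these two circles, we get the elliptic curve
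$$E=\C/\big(2\pi i\Z+(T_{\nu'}-T_\nu)\Z\big).$$
It contains a complete stage of the construction. Each $\phi_l(\alpha,y)$ therefore satisfies the assumptions of Lemma \ref{leglue} on $E$. The resulting holomorphic maps are the components of $u$, and the $\iota_j$ come from step 2).
\cqfd

{\bf Proof of Corollary \ref{corostrong}.} We may assume $\dim X\geq2$. Let $X\subset P$, where $P$ is a projective space or a product of two, and let $U$ be a neighborhood of $X$. We may assume that no projection is constant on $X$. Take $u$ as in Theorem \ref{theomain}. After composing with an isogeny, each component of $u$ is given by sections of a very ample line bundle on $E$. A general small perturbation of these sections makes $u$ birational onto its image.

Suppose that $x,x'\in X$ have distinct images under each projection. Then the orbit of $(x,x')$ under ${\rm Aut}^0(P)$ is open in $P\times P$. For small $\varepsilon$, an automorphism close to the identity thus moves $u(E)$ to a curve contained in $U$ and passing through $x$ and $x'$. This settles the case $P=\PP^N$. For a product, we join both points in this way to a general point of $X$.
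\cqfd

{\bf Proof of Corollary \ref{corolang}.} The general fiber of the Iitaka fibration of $X$ is a Calabi--Yau manifold. By Corollary \ref{corostrong}, elliptic curves arbitrarily close to $X$ pass through a dense set of points of $X$. Applying automorphisms of $\PP^N$ close to the identity, we get such curves through every point. The second assertion follows from the elliptic version of \cite[Lemma 0.3, iii)]{voisin}.
\cqfd

\subsection{Further questions and remarks}

\begin{rema}\label{remacoh}{\rm
Cohomological approximate connectedness requires in addition that the tangent lines of the curves be close to $T_X$, and imposes a positivity condition on their classes. Our construction does not give the first property: where $(\alpha,y)$ has a very small derivative, the correction of Lemma \ref{leglue} may determine the tangent direction.}
\end{rema}

The recurrence argument matches an end of an annulus with an earlier end of the same orientation, and this produces genus one. To get a sphere, one would have to match the ends of two discs with opposite orientations.

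\begin{question}
Is a simply connected projective Calabi--Yau manifold a Hausdorff limit of rational curves?
\end{question}

Finally, the expected dimension of the space of elliptic curves in a Calabi--Yau manifold is zero. One may therefore hope to remove the jumps inside $X$ when the linearized problem is nondegenerate. This is impossible on a $K3$ surface containing no curve, although Theorem \ref{theoannuli} applies to it.

\begin{question}
If $X$ is simply connected and $H^0(X,\Omega^2_X)=0$, can the curves of Theorem \ref{theorunge} be chosen inside $X$?
\end{question}

\end{document}
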